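# On the Interpolation of Flattening Norms and the Asymptotic Spectrum of Tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Kouba's factorization theorem for matrix-valued analytic functions to laminar families of tensor legs. We deduce that, for every noncrossing weight $\theta$ on bipartitions, the upper quantum functional of Christandl, Vrana and Zuiddam satisfies
$$F^\theta(T\otimes T')=F^\theta(T)F^\theta(T'),\qquad F^\theta(T\oplus T')=F^\theta(T)+F^\theta(T').$$
It is therefore a point of Strassen's asymptotic spectrum of complex tensors. This was known for weights carried by single legs.

We also construct explicit points of the asymptotic spectrum of LOCC transformations: of every order for noncrossing weights, and of order at least $1/2$ for arbitrary weights. As an application we compute the asymptotic partition rank relative to any noncrossing family of bipartitions.

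## 1. Introduction, notation and background

Throughout, $k\ge2$ is fixed, and a tensor is an element of $V=V_1\otimes\dots\otimes V_k$, where the $V_i$ are finite-dimensional complex Hilbert spaces. Its Hilbert norm is $\|T\|$. The product $T\otimes T'$ and the sum $T\oplus T'$ are formed leg by leg. A *restriction* of $T$ is a tensor $(A_1\otimes\dots\otimes A_k)T$ with $A_i$ linear.

A *universal spectral point* is a nonnegative function on tensors which is additive under $\oplus$, multiplicative under $\otimes$, equal to $1$ on the scalar $1$, and nonincreasing under restriction. Strassen [S] proved that $S^{\otimes n}$ is a restriction of a direct sum of $2^{o(n)}$ copies of $T^{\otimes n}$ if and only if $F(S)\le F(T)$ for every such $F$. The proof is not constructive, and finding these functions explicitly is a central problem of the theory.

Let $\mathcal B$ be the set of nonempty subsets of $\{1,\dots,k-1\}$. Each bipartition of the legs has exactly one side in $\mathcal B$. For $b\in\mathcal B$ put $V_b=\bigotimes_{i\in b}V_i$, and let $T_b:V_{b^c}^*\to V_b$ be the flattening of $T$. We write $R_b(T)$ for its rank and $\|T\|_{p,b}$ for its Schatten $p$-norm (a quasi-norm if $p<1$). The operator $T_bT_b^*$ is the *marginal* of $T$ on $b$. An operator on $V_b$ acts on $V$ by tensoring with the identity.

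A family $\mathcal L\subset\mathcal B$ is *laminar* if any two of its members are nested or disjoint, that is, if the bipartitions are noncrossing. A *weight* is a probability $\theta$ on $\mathcal B$. It is laminar if its support is.

For a partition $\lambda$ of $n$, let $P^b_\lambda$ be the projection onto the $\lambda$-isotypic component of $V_b^{\otimes n}$, and let $H(\bar\lambda)$ be the entropy of $\lambda/n$, with natural logarithms. Let $\theta$ be carried by a laminar family $\mathcal L$. Its *upper quantum functional* [CVZ] is given by $F^\theta(0)=0$ and
$$\log F^\theta(T)=\sup\Big\{\sum_{b\in\mathcal L}\theta_bH(\bar\lambda_b)\ :\ n\ge1,\ \lambda_b\vdash n,\ \Pi_\lambda T^{\otimes n}\neq0\Big\},\qquad \Pi_\lambda=\prod_{b\in\mathcal L}P^b_{\lambda_b}.\tag{1.1}$$
The factors of $\Pi_\lambda$ commute and $\sum_\lambda P_\lambda^b=1$, so enlarging $\mathcal L$ does not change $F^\theta$.

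Christandl, Vrana and Zuiddam showed that $F^\theta$ is monotone, subadditive and submultiplicative. When every bipartition in the support separates a single leg from the others, they showed that $F^\theta$ equals a supermultiplicative and superadditive *lower* functional, and hence is a spectral point. Our question is the one this leaves for $k\ge4$: is $F^\theta$ a spectral point for every laminar $\theta$?

We will see that it is. The closest earlier work is the following.

- Botero, Christandl, Fraser, Leigh and Nieuwboer [BCFLN] showed that the upper and lower functionals differ in general, which rules out the method of [CVZ]. They also proved the existence of spectral points that agree with both functionals wherever the two coincide.
- Alman, Li and Pratt [ALP] proved the existence of further spectral points for tensors with more than three legs.
- For single legs, Sakabe, Doğan and Walter [SDW] identified $F^\theta$ with Strassen's support functional.

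These three preprints are described from memory, and none of their results is used. We know of no earlier answer to the question above.

We reach $F^\theta$ as a limit of finer invariants. For $0<\alpha\le1$, a *spectral point of order $\alpha$* is an additive, multiplicative, normalized function $F\geq 0$, invariant under isometries of the legs, such that
$$F(cT)=|c|^{2\alpha}F(T),\qquad F(QT)^{1/\alpha}+F((1-Q)T)^{1/\alpha}\le F(T)^{1/\alpha}\tag{1.2}$$
for every orthogonal projection $Q$ on one leg. By Jensen and Vrana [JV], these functions and the universal spectral points (order $0$) form the asymptotic spectrum of LOCC transformations. Vrana [V] constructed such points for weights on single legs. For general weights, Bugár and Vrana [BV] constructed subadditive and submultiplicative functionals, and proved that spectral points exist below them.

Our functionals come from complex interpolation. Let $dt$ be the Haar probability on the circle $\mathbb T$. Given $\theta$, fix a measurable map $t\mapsto b(t)\in\mathcal B$ with law $\theta$. For $0<p<2$ put
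$$I_p(T)=\inf\Big\{\operatorname*{ess\,sup}_t\|f(t)\|_{p,b(t)}\ :\ f\in H^\infty(V),\ f(0)=T\Big\},\qquad \sigma=\frac1p-\frac12 .$$
We denote by $\omega_b$ the analytic function on the disc whose real part is the Poisson integral of the indicator of $\{t:b(t)=b\}$, and such that $\omega_b(0)=\theta_b$.

The main tool is Kouba's method [K, Theorem 2.3], which develops a theorem of Pisier [P1]. One factors an analytic function measurably on the boundary, replaces one factor by an outer function, and absorbs the leftover contraction into the other factor. Pisier [P2] used this method to interpolate Haagerup tensor products. We apply it along a tree, and to quasi-norms.

We now list the known facts that we use.

**Schatten norms** ([Bh]). We use Hölder's inequality for all positive exponents. For $q\le1$ we use $\|X+Y\|_q^q\le\|X\|_q^q+\|Y\|_q^q$ and, for $A,B\ge0$, $\|A\|_q+\|B\|_q\le\|A+B\|_q$. The symbol $\|\cdot\|_{1/0}$ denotes the operator norm.

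**The Wiener–Masani theorem** ([H, Lecture XI]). If $W$ is a measurable matrix function on $\mathbb T$ with $0<\eta\le W\le C$, then $W=GG^*$ a.e. for some $G$ with $G,G^{-1}\in H^\infty$.

**Duality** ([CCRSW]). Let $1\le p<2$, and let $\langle\cdot,\cdot\rangle$ be the bilinear pairing given by orthonormal bases of the legs. Then
$$I_p(T)=\sup\big\{|\langle T,h(0)\rangle|\ :\ h\in H^\infty(V),\ \|h(t)\|_{p',b(t)}\le1\text{ a.e.}\big\}.\tag{1.3}$$

**Schur–Weyl duality** ([FH], [CVZ]). Let $d=\dim V_b$. For each $n$, at most $(n+1)^d$ of the $P^b_\lambda$ are nonzero. If $D$ acts on $V_b$ with singular values $\mu_1\ge\mu_2\ge\cdots$, then
$$\operatorname{rank}P^b_\lambda\le(n+1)^{d^2}e^{nH(\bar\lambda)},\qquad\|P^b_\lambda D^{\otimes n}\|_\infty\le\prod_i\mu_i^{\lambda_i}.\tag{1.4}$$
If $c\subset b$ or $c\cap b=\emptyset$, then $P^b_\lambda$ commutes with every $P^c_\nu$, and with $D^{\otimes n}$ for every operator $D$ on $V_c$. This holds because both kinds of operator commute with the permutations of the $n$ copies of $V_b$.

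The paper is arranged as follows. Section 2 contains the factorization theorem and the resulting formula for $I_p$. In Section 3 we show that $I_p^p$ is a spectral point of order $p/2$. In Section 4 we let $p\to0$ and obtain $F^\theta$. Section 5 gives applications.

## 2. The factorization theorem

Fix a laminar family $\mathcal L=\{b_1,\dots,b_m\}$, listed by nondecreasing cardinality. Thus for $j<l$, either $b_j\subset b_l$ or $b_j\cap b_l=\emptyset$.

**Definition 2.1.** For $s\in[0,\infty)^m$ put
$$N_s(T)=\inf\Big\{\|\phi\|\prod_{j=1}^m\|D_j\|_{1/s_j}\ :\ T=D_1D_2\cdots D_m\phi\Big\},$$
where $\phi\in V$ and $D_j$ is an operator on $V_{b_j}$.

It is convenient to regard $\phi$ as a last factor $D_{m+1}:\mathbb C\to V$, with $b_{m+1}=\{1,\dots,k\}$ and $s_{m+1}=1/2$. For $j\le m$, let $j^+$ be the least $l>j$ with $b_l\supset b_j$.

**Lemma 2.2.**

1. *Let $C$ be an operator on $V_{b_j}$. Replacing $D_j$ by $D_jC$ has the same effect on the product as replacing $D_{j^+}$ by $CD_{j^+}$.*
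2. *We have $N_s(T)\ge\|T\|$. For $T\neq0$ the infimum is attained with $D_j\ge0$ and $\|D_j\|_{1/s_j}=1$ for all $j\le m$.*
3. *The infimum is unchanged if the $D_j$, $j\le m$, are required to be positive and invertible. In particular, $N_s$ is upper semicontinuous.*

**Proof.** If $j<l<j^+$, then $b_l$ is disjoint from $b_j$, so $C$ commutes with $D_l$. This gives 1. When $C$ is a contraction, moving it into $D_{j^+}$ in this way does not increase any Schatten norm of that factor.

The inequality in 2 follows from $\|D\|_\infty\le\|D\|_q$. The infimum is attained by compactness. To make the factors positive, write $D_j=(D_jD_j^*)^{1/2}U_j$ with $U_j$ unitary and move $U_j$ into $D_{j^+}$, successively for $j=1,\dots,m$.

For 3, do the same with $D_j=(D_jD_j^*+\eta)^{1/2}C_j$, where $C_j$ is a contraction, and let $\eta\to0$. Then $N_s$ is the infimum of the continuous functions $T\mapsto\|D_m^{-1}\cdots D_1^{-1}T\|\prod\|D_j\|_{1/s_j}$. ∎

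The next lemma is a form of the classical interpolation of Schatten classes.

**Lemma 2.3.** *Let $G$ be a matrix function with $G,G^{-1}\in H^\infty$. Let $a\ge0$ be a simple function on $\mathbb T$ with mean $\bar a$. If $\|G(t)\|_{1/a(t)}\le1$ a.e., then $\|G(0)\|_{1/\bar a}\le1$.*

**Proof.** Let $\mu_i(z)$ be the singular values of $G(z)$ in decreasing order, and put $\nu_i=\exp\int\log\mu_i(t)\,dt$. Since $\log\|\wedge^nG\|_\infty$ is subharmonic,
$$\prod_{i\le n}\mu_i(0)\le\prod_{i\le n}\nu_i\qquad\text{for all }n.$$
Note that $\mu_i(t)\le1$. If $\bar a=0$, the case $n=1$ finishes the proof.

Otherwise Weyl's majorization lemma gives $\sum\mu_i(0)^{1/\bar a}\le\sum\nu_i^{1/\bar a}$. By Jensen's inequality for the probability $a\,dt/\bar a$,
$$\nu_i^{1/\bar a}\le\exp\int_{a>0}\log\big(\mu_i^{1/a}\big)\,\frac{a\,dt}{\bar a}\le\int_{a>0}\mu_i^{1/a}\,\frac{a\,dt}{\bar a}.$$
The right side has sum over $i$ at most $1$. ∎

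**Theorem 2.4.** *Let $s:\mathbb T\to[0,\infty)^m$ be a simple function with mean $\bar s$. Let $f\in H^\infty(V)$ and $\varepsilon>0$. Then $f=G_1\cdots G_m\Phi$, where $\Phi\in H^\infty(V)$, each $G_j$ is an invertible $H^\infty$ function with values in the operators on $V_{b_j}$, and almost everywhere*
$$\|G_j(t)\|_{1/s_j(t)}\le1+\varepsilon,\qquad\|\Phi(t)\|\le N_{s(t)}(f(t))+\varepsilon .$$
*Consequently*
$$\log N_{\bar s}(f(0))\le\int\log N_{s(t)}(f(t))\,dt.\tag{2.1}$$

**Proof.** Enumerate a countable dense set of $m$-tuples of positive invertible operators. For each $t$, select the first tuple that computes $N_{s(t)}(f(t))$ with error less than $\varepsilon$, and normalize it. By Lemma 2.2, this gives measurable functions satisfying
$$f(t)=D_1(t)\cdots D_m(t)\phi(t),\qquad\|D_j(t)\|_{1/s_j(t)}\le1,\qquad\|\phi(t)\|\le N_{s(t)}(f(t))+\varepsilon.\tag{2.2}$$
Since $s$ takes finitely many values, there is $\eta>0$ such that, for all $j$ and $t$,
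$$\|D\|_{1/s_j(t)}\le1\ \Longrightarrow\ \|(DD^*+\eta)^{1/2}\|_{1/s_j(t)}\le1+\varepsilon$$
for operators $D$ on $V_{b_j}$.

Suppose that the first $j-1$ factors have been replaced by $G_1,\dots,G_{j-1}$, and that the remaining factors obey the bounds in (2.2). The Wiener–Masani theorem provides an invertible $G_j$ in $H^\infty$ with $G_jG_j^*=D_jD_j^*+\eta$. It satisfies the required bound. Moreover $D_j=G_jC_j$ with $C_j(t)$ a contraction. Moving $C_j$ into $D_{j^+}$ preserves the bounds in (2.2).

After $m$ steps, the last factor is the boundary value of $\Phi=G_m^{-1}\cdots G_1^{-1}f\in H^\infty(V)$. This proves the factorization.

By Lemma 2.3 and the subharmonicity of $\log\|\Phi\|$,
$$\log N_{\bar s}(f(0))\le m\log(1+\varepsilon)+\int\log\big(N_{s(t)}(f(t))+\varepsilon\big)\,dt.$$
Letting $\varepsilon$ decrease to $0$ gives (2.1). ∎

**Corollary 2.5.** *If $\theta$ has support $\mathcal L$ and $0<p<2$, then $I_p=N_{\sigma\theta}$.*

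**Proof.** Let $e_b$ be the unit coordinate vector of index $b\in\mathcal L$. Write a flattening in polar form as $X_b=AU$ with $A\ge0$. The factorization $X_b=A^{p\sigma}\cdot A^{p/2}U$, with all other factors equal to $1$, shows that $N_{\sigma e_b}(X)\le\|X\|_{p,b}$. Applying (2.1) with $s(t)=\sigma e_{b(t)}$ gives $N_{\sigma\theta}\le I_p$.

Conversely, let $T=D_1\cdots D_m\phi$ with $D_j$ positive and invertible and $\|D_j\|_{1/(\sigma\theta_{b_j})}=1$. Put
$$f=D_1^{\omega_{b_1}/\theta_{b_1}}\cdots D_m^{\omega_{b_m}/\theta_{b_m}}\phi .$$
This function is bounded and analytic, and $f(0)=T$.

Where $b(t)=b_j$, the $j$-th factor has $1/\sigma$-norm one and the other factors are unitary. Those on its right preserve $\|\phi\|$. Those on its left act inside $b_j$ or outside $b_j$, so they preserve $\|\cdot\|_{p,b_j}$. Hölder's inequality gives $\|f(t)\|_{p,b_j}\le\|\phi\|$. Hence $I_p\le N_{\sigma\theta}$ by Lemma 2.2. ∎

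*Remark.* In particular, for a laminar weight $I_p$ does not depend on the choice of the map $b(t)$.

## 3. The case of positive order

The object of this section is the following result.

**Theorem 3.1.** *Let $0<p<2$. The function $I_p^p$ is a spectral point of order $p/2$ in each of the following cases.*

1. *The weight $\theta$ is arbitrary and $p\ge1$.*
2. *The weight $\theta$ is laminar and $p$ is arbitrary.*

We divide the proof into four lemmas.

**Lemma 3.2.** *For every weight and every $0<p<2$:*

1. *$I_p(f(0))\le\exp\int\log\|f(t)\|_{p,b(t)}\,dt$ for $f\in H^\infty(V)$;*
2. *$I_p((A_1\otimes\dots\otimes A_k)T)\le I_p(T)\prod_i\|A_i\|_\infty$;*
3. *$I_p(QT)^2+I_p((1-Q)T)^2\le I_p(T)^2$ for every orthogonal projection $Q$ on one leg;*
4. *$I_p(T+T')^p\le I_p(T)^p+I_p(T')^p$ if $p\le1$.*

**Proof.** For 1, let $g$ be a scalar outer function of modulus $(\|f(t)\|_{p,b(t)}+\varepsilon)^{-1}$. Use $fg/g(0)$ in the definition of $I_p$, and let $\varepsilon\to0$. Statements 2 and 4 follow from the corresponding inequalities for each $\|\cdot\|_{p,b}$.

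For a matrix $X$ we have
$$\|QX\|_p^2+\|(1-Q)X\|_p^2=\|X^*QX\|_{p/2}+\|X^*(1-Q)X\|_{p/2}\le\|X\|_p^2,$$
and likewise with $Q$ on the right. If $f(0)=T$, then 1 and Jensen's inequality bound the left side of 3 by $\int\|f(t)\|^2_{p,b(t)}\,dt$. This proves 3. ∎

**Lemma 3.3.** *If $1\le p<2$, then $I_p^p$ is multiplicative and additive for every weight.*

**Proof.** For every $q$ and $b$, the quantity $\|\cdot\|_{q,b}$ is multiplicative under $\otimes$, and it turns $\oplus$ into an $\ell_q$-sum. Using $f\otimes f'$ and $f\oplus f'$ in the definition of $I_p$ gives the upper bounds. Using $h\otimes h'$ and $ah\oplus a'h'$ in (1.3), with $\|(a,a')\|_{p'}\le1$, gives the lower bounds. ∎

This use of duality is familiar from the multiplicativity of completely bounded norms (compare [DJKR]). It is not available for $p<1$, which is the range we need in Section 4. There we describe the optimal factorizations instead. The scheme follows Kempf and Ness [KN]: critical points are stable under products and are global minima. Here the second fact will come from Theorem 2.4.

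Fix $\mathcal L$ and $s\in(0,\infty)^m$. Put $\sigma=\sum_{j\le m}s_j$, $\theta=s/\sigma$ and $1/p=1/2+\sigma$. For a unit tensor $\psi$ with marginal $\rho_j$ on $b_j$, define
$$\Psi_w(\psi)=\rho_1^{w_1}\cdots\rho_m^{w_m}\psi\qquad(w\in\mathbb C^m),$$
where every power of $\rho_j$ vanishes on its kernel.

Let $Q_j$ be the support projection of $\rho_j$. Let $\hat\rho_j$ be $\rho_j$ with the eigenvalue $0$ replaced by the least nonzero eigenvalue. We claim that
$$\Psi_w(\psi)=\hat\rho_1^{\,w_1}\cdots\hat\rho_m^{\,w_m}\psi .\tag{3.1}$$
Indeed, $Q_j\psi=\psi$, and $Q_j$ commutes with $\rho_l$ for $l>j$. The latter is clear if $b_j$ and $b_l$ are disjoint, and follows from $Q_j\rho_l=\rho_l=\rho_lQ_j$ if $b_j\subset b_l$. So each factor in (3.1) acts on a vector in the range of the corresponding $Q_j$.

**Lemma 3.4.** *Every $T\ne0$ can be written $T=N_s(T)\Psi_s(\psi)$ with $\psi$ a unit tensor.*

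**Proof.** We may assume $N_s(T)=1$. Take an optimal factorization as in Lemma 2.2, so that $\|\phi\|=1$. For $j\le m+1$ put $\tau_j=(D_jD_j^*)^{1/(2s_j)}$. Each $\tau_j$ has trace one, and $\tau_{m+1}=\phi\phi^*$.

Let $X$ be Hermitian and $\|D\|_q=1$. For real $x$, the operator $D^*e^{2xX}D$ is positive definite on the fixed space $(\ker D)^\perp$. Hence $\|e^{xX}D\|_q^q=\operatorname{tr}(D^*e^{2xX}D)^{q/2}$ is smooth in $x$ for every $q>0$, and
$$\frac{d}{dx}\Big|_{x=0}\log\|e^{xX}D\|_q=\operatorname{tr}\big(X(DD^*)^{q/2}\big).$$

Now let $X$ act on $V_{b_j}$. Replace $D_j$ by $D_je^{-xX}$ and $D_{j^+}$ by $e^{xX}D_{j^+}$. The product is still $T$. Since $D_j$ is self-adjoint, optimality at $x=0$ gives
$$\operatorname{tr}(X\tau_j)=\operatorname{tr}\big((X\otimes1)\tau_{j^+}\big).$$
So $\tau_j$ is a partial trace of $\tau_{j^+}$. By descending induction, $\tau_j$ is the marginal of $\phi$ on $b_j$. As $D_j=\tau_j^{s_j}$, we may take $\psi=\phi$. ∎

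**Lemma 3.5.** *For every unit tensor $\psi$ we have $N_s(\Psi_s(\psi))=1$.*

**Proof.** Write $\Psi_w$ for $\Psi_w(\psi)$. It is entire in $w$, and bounded when $\operatorname{Re}w$ is bounded. Its defining factorization shows that
$$N_{\operatorname{Re}w}(\Psi_w)\le1\qquad\text{whenever all }\operatorname{Re}w_j\ge0.\tag{3.2}$$

*First suppose $\sigma<1/2$*, so that $p>1$. Put $w(z)=(\sigma\omega_{b_j}(z))_{j\le m}$ and
$$h(z)=\overline{\Psi_{-\overline{w(z)}}}.$$
Then $h\in H^\infty(V)$ and $w(0)=s$. By (3.1), $\langle\Psi_s,h(0)\rangle=\|\psi\|^2=1$.

Where $b(t)=b_j$, we have
$$\overline{h(t)}=U_1\cdots U_j\,\hat\rho_j^{\,-\sigma}\psi',\qquad\psi'=U_{j+1}\cdots U_m\psi,$$
where $U_l$ is an imaginary power of $\hat\rho_l$.

The marginal of $\psi'$ on $b_j$ is $\rho_j$. To see this, suppose that a vector has marginal $\rho_i$ on $b_i$ for all $i\le l$. Applying $U_l$ preserves the marginal on $b_l$, because $U_l$ commutes with $\rho_l$. It therefore preserves the marginals on subsets of $b_l$, and it also preserves those on sets disjoint from $b_l$. The assertion follows by descending induction on $l$.

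The unitaries $U_1,\dots,U_j$ do not affect the singular values of the flattening at $b_j$. For $h(t)$ these are therefore the numbers $\mu^{1/2-\sigma}$, where $\mu$ runs over the nonzero eigenvalues of $\rho_j$. Since $1/2-\sigma=1/p'$, we get $\|h(t)\|_{p',b(t)}=1$. By (1.3) and Corollary 2.5, $N_s(\Psi_s)\ge1$.

*Now let $\sigma$ be arbitrary.* Choose $0<\gamma<1$ with $\gamma\sigma<1/2$. Let $\zeta$ map the disc conformally onto the strip $0<\operatorname{Re}z<1$, with $\zeta(0)=\gamma$. Apply (2.1) to $f=\Psi_{\zeta s}$ and to the exponents $(\operatorname{Re}\zeta(t))\,s$. By the first case,
$$0=\log N_{\gamma s}(\Psi_{\gamma s})\le\int\log N_{(\operatorname{Re}\zeta(t))s}\big(\Psi_{\zeta(t)s}\big)\,dt.$$
By (3.2) the integrand is nonpositive, so it vanishes almost everywhere. Thus $N_s(\Psi_{(1+iy)s})=1$ for almost every real $y$. Letting $y\to0$ along such values, upper semicontinuity gives $N_s(\Psi_s)\ge1$. ∎

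**Proof of Theorem 3.1.** Normalization and homogeneity are clear. Lemma 3.2 gives invariance under isometries of the legs and the inequality in (1.2). Case 1 now follows from Lemma 3.3.

In case 2, $I_p=N_s$ with $s=\sigma\theta$. We may assume that $T$ and $T'$ are nonzero. By Lemma 3.4, write $T=c\Psi_s(\psi)$ and $T'=c'\Psi_s(\psi')$, where $c=N_s(T)$ and $c'=N_s(T')$.

The marginals of $\psi\otimes\psi'$ are $\rho_j\otimes\rho'_j$. Hence $T\otimes T'=cc'\,\Psi_s(\psi\otimes\psi')$, and Lemma 3.5 gives $N_s(T\otimes T')=cc'$.

Next put $C^p=c^p+c'^p$, $a=(c/C)^p$ and $a'=(c'/C)^p$. The unit tensor $\chi=\sqrt a\,\psi\oplus\sqrt{a'}\,\psi'$ has marginals $a\rho_j\oplus a'\rho_j'\oplus0$, since $b_j$ and its complement are both nonempty. As $1/2+\sigma=1/p$,
$$\Psi_s(\chi)=a^{1/p}\Psi_s(\psi)\oplus a'^{1/p}\Psi_s(\psi')=C^{-1}(T\oplus T').$$
Lemma 3.5 gives $N_s(T\oplus T')=C$. ∎

## 4. The case of order zero

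We can now answer the question of Section 1.

**Theorem 4.1.** *For every laminar weight $\theta$ and every tensor $T$,*
$$F^\theta(T)=\lim_{p\to0}I_p(T)^p=\lim_{\sigma\to\infty}N_{\sigma\theta}(T)^{1/\sigma}.$$
*Moreover, $F^\theta$ is a universal spectral point.*

Unlike (1.1), the last expression involves no tensor powers of $T$. The proof rests on two estimates. Below, $\operatorname{poly}(n)$ denotes a polynomial depending only on the dimensions of the legs of $T$.

**Lemma 4.2.** *Let $s\in(0,\infty)^m$, and let $\lambda_1,\dots,\lambda_m$ be partitions of $n$. Then*
$$N_s(T)\ge\|\Pi_\lambda T^{\otimes n}\|^{1/n}\exp\Big(\sum_js_jH(\bar\lambda_j)\Big).$$

**Proof.** Let $T=D_1\cdots D_m\phi$ with $\|D_j\|_{1/s_j}=1$, and write $P_j=P^{b_j}_{\lambda_j}$. Since $P_l$ commutes with $D_j^{\otimes n}$ for $j<l$,
$$\Pi_\lambda T^{\otimes n}=(P_1D_1^{\otimes n})\cdots(P_mD_m^{\otimes n})\,\phi^{\otimes n}.$$
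If $\mu_i$ are the singular values of $D_j$, the numbers $\mu_i^{1/s_j}$ have sum one. By (1.4) and Gibbs' inequality,
$$\|P_jD_j^{\otimes n}\|_\infty\le\prod_i\big(\mu_i^{1/s_j}\big)^{s_j\lambda_{j,i}}\le e^{-ns_jH(\bar\lambda_j)}.$$
Multiplying these bounds and taking the infimum over factorizations proves the lemma. ∎

**Lemma 4.3.** *If $\theta$ is laminar and $p\le1$, then $I_p(T)\le\|T\|\,F^\theta(T)^\sigma$.*

**Proof.** For any tensor $X$ we have $\|X\|_{p,b}\le R_b(X)^\sigma\|X\|$. Lemma 3.2(1), applied to a constant function, gives
$$I_p(X)\le\|X\|\prod_bR_b(X)^{\sigma\theta_b}.\tag{4.1}$$
The tensor $\Pi_\lambda T^{\otimes n}$ lies in the range of each $P^b_{\lambda_b}$. When it is nonzero, (1.1) and (1.4) therefore give
$$\prod_bR_b(\Pi_\lambda T^{\otimes n})^{\theta_b}\le\operatorname{poly}(n)\,F^\theta(T)^n.\tag{4.2}$$
There are polynomially many such terms, and their sum is $T^{\otimes n}$. By Theorem 3.1, Lemma 3.2(4) and the inequality $p\sigma\le1$,
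$$I_p(T)^{pn}=I_p(T^{\otimes n})^p\le\sum_\lambda I_p(\Pi_\lambda T^{\otimes n})^p\le\operatorname{poly}(n)\,\|T\|^{pn}F^\theta(T)^{p\sigma n}.$$
Take $n$-th roots and let $n\to\infty$. ∎

**Proof of Theorem 4.1.** Assume $T\neq0$, and note that $p\sigma=1-p/2\to1$. Lemma 4.3 gives $\limsup I_p(T)^p\le F^\theta(T)$.

If $\Pi_\lambda T^{\otimes n}\ne0$, then Lemma 4.2 and Corollary 2.5 give
$$\liminf_{p\to0}I_p(T)^p\ge\exp\Big(\sum_b\theta_bH(\bar\lambda_b)\Big).$$
Taking the supremum over $n$ and $\lambda$ proves the formula.

Additivity, multiplicativity and normalization pass to the limit from Theorem 3.1. Monotonicity under restriction follows from Lemma 3.2(2), since the $p$-th power of a positive constant tends to $1$. ∎

*Remark.* The function $F^\theta$ is the largest universal spectral point below $\prod_bR_b^{\theta_b}$. It lies below this product by (4.1). Conversely, let $F$ be any spectral point below the product. A sum of tensors is a restriction of their direct sum, so
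$$F(T)^n\le\sum_\lambda F(\Pi_\lambda T^{\otimes n}).$$
Then (4.2) yields $F\le F^\theta$.

## 5. Applications

We first check that the points obtained are all different.

**Corollary 5.1.** *Distinct laminar weights give distinct functionals $F^\theta$. For fixed $p$, distinct weights covered by Theorem 3.1 give distinct functionals $I_p^p$.*

**Proof.** Let $\psi$ be a unit tensor such that, in each flattening, all nonzero singular values are equal. Write $R_b=R_b(\psi)$. We claim that
$$I_p(\psi)=\prod_bR_b^{\sigma\theta_b}.$$
For laminar $\theta$ this follows from Lemma 3.5, because $\Psi_s(\psi)=\prod_j R_{b_j}^{-s_j}\,\psi$. For $p\ge1$ it follows from (4.1) and from (1.3) with $h=\prod_bR_b^{\sigma\omega_b}\,\bar\psi$.

For a set $c$ of at least two legs, with $k\in c$, let $\psi$ be $(e_0^{\otimes c}+e_1^{\otimes c})/\sqrt2$ tensored with unit vectors on the other legs. Then $R_b=2$ if $b$ meets $c$, and $R_b=1$ otherwise. So each of the functionals in question determines $\sum_{b\cap c=\emptyset}\theta_b$ for all such $c$. For $c=\{k\}$ this sum is $1$. Möbius inversion recovers $\theta$. ∎

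Thus, for $k=4$, we obtain three four-dimensional simplices of universal spectral points. Their common face is the three-dimensional simplex found in [CVZ].

For a family $\mathcal L\subset\mathcal B$ define
$$\operatorname{pr}_{\mathcal L}(T)=\min\Big\{\sum_{b\in\mathcal L}R_b(X_b)\ :\ T=\sum_{b\in\mathcal L}X_b\Big\},$$
where now $(X_b)_{b\in\mathcal L}$ is a family of tensors. For the single-leg bipartitions this is the slice rank, and for $\mathcal L=\mathcal B$ it is Naslund's partition rank [N]. The next theorem was proved for the slice rank in [CVZ].

**Theorem 5.2.** *For every laminar family $\mathcal L$ and every tensor $T$,*
$$\lim_{n\to\infty}\operatorname{pr}_{\mathcal L}(T^{\otimes n})^{1/n}=\min\{F^\theta(T)\ :\ \theta\text{ is carried by }\mathcal L\}.$$

We need a lemma. Let $\kappa_r(\rho)$ denote the sum of the $r$ largest eigenvalues of $\rho$.

**Lemma 5.3.** *Let $s\in(0,\infty)^m$, and let $\psi$ be a unit tensor with marginals $\rho_j$. If $\operatorname{pr}_{\mathcal L}(\Psi_s(\psi))\le r$, then $\sum_j\kappa_r(\rho_j)\ge1$.*

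**Proof.** For a subspace $K\subset V_{b_j}$ with orthogonal projection $P_K$, put $v_j(K)=\operatorname{tr}(\rho_jP_K)$ and $\widetilde K=K\otimes V_{b_j^c}$. We first show that
$$v_j(\hat\rho_j^{\,-x}K)\le v_j(K)\qquad(x\ge0).\tag{5.1}$$
Let $L=\log\hat\rho_j$, and let $P$ be the projection onto $e^{-xL}K$. Its derivative in $x$ is $-(1-P)LP-PL(1-P)$. In an eigenbasis of $\rho_j$, with eigenvalues $\mu_a$ for $\rho_j$ and $L_a$ for $L$, this gives
$$\frac d{dx}\operatorname{tr}(\rho_jP)=-\sum_{a,a'}|P_{aa'}|^2(\mu_a-\mu_{a'})(L_a-L_{a'}).$$
The right side is nonpositive, because $L$ is a nondecreasing function of $\rho_j$. This proves (5.1).

Put $\psi_j=\hat\rho_j^{\,s_j}\cdots\hat\rho_m^{\,s_m}\psi$ and $\psi_{m+1}=\psi$. Let $M_j$ index the maximal sets among $b_1,\dots,b_{j-1}$; these sets are pairwise disjoint. We prove by induction on $j$ that
$$\psi_j\in\sum_{i\in M_j}\widetilde K_i+\sum_{l=j}^m\widetilde Z_l,\qquad\sum_{i\in M_j}v_i(K_i)\le\sum_{i<j}\kappa_r(\rho_i),\tag{5.2}$$
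for some subspaces $K_i\subset V_{b_i}$ and $Z_l\subset V_{b_l}$ with $\dim Z_l\le r$. For $j=1$ this is the hypothesis, by (3.1).

Assume (5.2) for $j\le m$. Let $K\subset V_{b_j}$ be spanned by $Z_j$ and by the spaces $K_i\otimes V_{b_j\setminus b_i}$ with $i\in M_j$ and $b_i\subset b_j$. The projections onto the latter spaces commute, so the projection onto their span is at most their sum. Adding $Z_j$ adds a projection of rank at most $r$. Hence
$$v_j(K)\le\kappa_r(\rho_j)+\sum_{i\in M_j,\ b_i\subset b_j}v_i(K_i).$$

Apply $\hat\rho_j^{\,-s_j}$ to (5.2), and put $K_j=\hat\rho_j^{\,-s_j}K$. The spaces $\widetilde K_i$ with $b_i$ disjoint from $b_j$ are unchanged. Each $\widetilde Z_l$ with $l>j$ becomes a space of the same form, with $\dim Z_l$ unchanged. By (5.1) we obtain (5.2) for $j+1$.

For $j=m+1$, the unit vector $\psi$ lies in the span of the spaces $\widetilde K_i$, $i\in M_{m+1}$, whose projections commute. Therefore $1\le\sum_{i\in M_{m+1}}v_i(K_i)\le\sum_j\kappa_r(\rho_j)$. ∎

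**Proof of Theorem 5.2.** Assume $T\neq0$. By (1.1), $\log F^\theta(T)$ is a supremum of linear functions of $\theta$, so it attains its minimum, say $h_0$.

Apply (4.2) with a minimizing weight. Each term of $T^{\otimes n}=\sum_\lambda\Pi_\lambda T^{\otimes n}$ then has some flattening in $\mathcal L$ of rank at most $\operatorname{poly}(n)e^{nh_0}$. This gives the upper bound.

For the lower bound, fix $h<h'<h_0$. For each weight on $\mathcal L$ there are $n$ and $\lambda$ with
$$\Pi_\lambda T^{\otimes n}\ne0\qquad\text{and}\qquad\sum_b\theta_bH(\bar\lambda_b)>h'.$$
The second condition is open in $\theta$. By compactness, finitely many pairs $(n,\lambda)$ serve for all weights. Lemma 4.2 then provides a constant $C$ such that
$$\log N_s(T)\ge h'\sum_js_j-C\qquad(s\in(0,\infty)^m).$$

By (2.1) applied to a constant function, $\log N_s(T)$ is convex in $s$, and hence continuous on $(0,\infty)^m$. It follows that
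$$\Lambda(s)=\log N_s(T)-h\sum_js_j-\sum_j\log s_j$$
attains its minimum at some $s^*\in(0,\infty)^m$.

Write $T=c\,\Psi_{s^*}(\psi)$ as in Lemma 3.4. This factorization gives
$$\log N_s(T)\le\log c+\sum_js_j\log\operatorname{tr}\rho_j^{\,s_j^*/s_j},$$
with equality at $s=s^*$. Substituting the right side into $\Lambda$ produces a smooth function which also has a minimum at $s^*$. Setting its partial derivatives equal to zero, we find
$$-\operatorname{tr}(\rho_j\log\rho_j)=h+\frac1{s_j^*}>h\qquad(1\le j\le m).$$

By the law of large numbers, $\kappa_r(\rho_j^{\otimes n})\to0$ for every $j$, uniformly for $r\le e^{nh}$. Since $T^{\otimes n}=c^n\Psi_{s^*}(\psi^{\otimes n})$, Lemma 5.3 shows that $\operatorname{pr}_{\mathcal L}(T^{\otimes n})>e^{nh}$ for all large $n$. As $h<h_0$ was arbitrary, the theorem follows. ∎

*Remark.* For crossing weights we have treated only the orders $\alpha\ge1/2$. We do not know whether $I_p$ remains multiplicative for such weights when $p<1$, nor whether Theorem 5.2 has an analogue for the full partition rank. The obstacle is Lemma 2.2(1): an operator on $V_b$ cannot in general be moved past, or absorbed into, a factor whose legs cross $b$.
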